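# Finiteness of real structures and Klein actions beyond hyperkähler manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *Klein automorphism* of a complex manifold X is a holomorphic or anti-holomorphic diffeomorphism. These form a group KAut(X). A *real structure* is an anti-holomorphic involution, considered up to conjugation by Aut(X).

A compact Kähler manifold with c₁ = 0 in real cohomology has a finite étale cover which is a product of a torus, irreducible hyperkähler manifolds, and strict Calabi–Yau manifolds [Be]. Here *strict* means simply connected with holonomy SU(n), n ≥ 3.

### Previous results

Cattaneo and Fu [CF] proved that an irreducible hyperkähler manifold has finitely many real structures. They also proved that its Klein automorphism group is finitely presented, is of type FP∞, and has finitely many conjugacy classes of finite subgroups. Another proof is in [KY]. For tori and minimal surfaces, see [DIK].

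Dinh, Gachet, Lin, Oguiso, Wang and Yu [D+] proved finiteness of real structures for projective varieties that satisfy the nef cone conjecture or have virtually solvable Aut/Aut⁰. Together with Gachet's cone theorem for finite quotients [Ga], this covers projective manifolds with c₁ = 0 and no strict Calabi–Yau factor.

For strict Calabi–Yau threefolds the cone conjecture is open. To my knowledge, finiteness of real structures and finite generation of Aut(X) were known for them only under additional hypotheses. Examples are Picard number at most 3, strict positivity of c₂ on the nef cone, or the cone conjecture itself; see [LOP]. Dinh and Oguiso ask whether a smooth minimal variety can have infinitely many real forms [DO, Problem 1.3].

### New results

**Theorem A.** *Let X be a compact connected Kähler manifold with c₁(X) = 0 in H²(X,ℝ), having no strict Calabi–Yau factor of dimension ≥ 4. Then:*

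1. *X has finitely many real structures.*
2. *Each finite group has finitely many Klein actions on X up to conjugacy.*
3. *KAut(X)/Aut⁰(X) and Aut(X)/Aut⁰(X) have finitely many conjugacy classes of finite subgroups. These groups, and the normalizers of their finite subgroups, are finitely presented and of type FP∞.*

*Strict factors of dimension ≥ 4 may be allowed if each satisfies the nef cone conjecture or has virtually solvable automorphism group.*

This contains the results of [CF] on real structures, Aut and KAut. It applies unconditionally to **every Calabi–Yau threefold**. It also applies to all compact Kähler holomorphic symplectic manifolds, projective or not, and to finite étale quotients of products of all these. It answers the Dinh–Oguiso question negatively for threefolds of Kodaira dimension zero. I do not settle general strict factors of dimension ≥ 4, and I make no claim about Bir(X).

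The main work is the following structure theorem. Its terms are defined in §2.

**Theorem B.** *Let X be a strict Calabi–Yau threefold and Γ the image of KAut(X) in GL(Pic X). At least one of the following holds.*

- *(a) Γ has a normal arithmetic subgroup, possibly trivial, with virtually polycyclic quotient.*
- *(b) There is a KAut(X)-equivariant contraction φ: X → S with dim S ≥ 2 and c₂(X)·φ\*N¹(S) = 0. The action of Γ on Amp(S) is of polyhedral type and has virtually unipotent kernel.*

The proof assumes neither the cone conjecture nor semiampleness of nef divisors. If no contraction as in (b) arises, two intersection inequalities (§3) show that an arithmetic group keeps some integral class ample (§4). Szendrői's finiteness theorem then shows that a finite-index subgroup of this group consists of automorphisms.

## 2. Group theory

Call a group *tame* if it has finitely many conjugacy classes of finite subgroups and the normalizer of each is of type F∞, that is, finitely presented and FP∞. One may use centralizers instead of normalizers. This class was studied by Lück [Lü], and the lemmas in this section are essentially standard.

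A subgroup of GLₙ(ℤ) is *arithmetic* if it has finite index in the integral points of its Zariski closure. This property passes to commensurable subgroups of GLₙ(ℤ) and to centralizers. Arithmetic groups are therefore tame, by [PR, Theorem 4.3] and [BS].

Virtually polycyclic groups are tame, and virtually solvable subgroups of GLₙ(ℤ) are virtually polycyclic [Se].

**Lemma 2.1.**

1. *Tameness passes to finite-index subgroups, normalizers of finite subgroups, and quotients by finite normal subgroups.*
2. *Let Γ → Q be surjective with Q tame. If the preimage of every finite subgroup is tame, then Γ is tame. This applies whenever the kernel is virtually polycyclic.*
3. *Tameness passes to finite products and to wreath products Γ ≀ Sₘ.*

*Proof.* (1) The assertions about finite index and quotients are immediate. Let H be finite. The pairs (H,H′), with H′ finite and normalizing H, lie in finitely many Γ-conjugacy classes, because HH′ is finite. An element conjugating one such pair to another normalizes H. Finally, the centralizer of H′ in N(H) is commensurable with C(HH′).

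(2) Let K be the kernel. Every finite subgroup is conjugate into one of finitely many tame preimages, so there are finitely many conjugacy classes.

Let H be finite with image H̄. The kernel of N(H) → N(H̄) has finite index in the normalizer of H in KH, so it is F∞. The group N(H̄) acts on the finite set of K-conjugacy classes of finite subgroups of KH. The image of N(H) is the stabilizer of the class of H, so it has finite index. Thus N(H) is F∞.

(3) Products follow by applying (2) twice. For wreath products, finite subgroups have bounded order. Fix a finite group F and a map F → Sₘ, and let F₁,…,Fᵣ be the stabilizers of orbit representatives. By Shapiro's lemma, the lifts to Γ ≀ Sₘ, up to Γᵐ-conjugacy, form the finite set ∏ Hom(Fᵢ,Γ)/Γ. The centralizer of a lift in Γᵐ is the product of the centralizers of the images of the Fᵢ. ∎

Let C ⊂ ℝⁿ be an open convex cone containing no line, preserved by Γ ⊂ GLₙ(ℤ). The action is *of polyhedral type* if C ⊂ ΓΠ for a cone Π generated by finitely many rational points of C̄. This property passes to finite-index subgroups and to overgroups preserving C and the lattice.

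**Lemma 2.2** (compare [CF, §7]). *Suppose the action is of polyhedral type. Then Γ is tame. For finite H ⊂ Γ, the action of its centralizer C_Γ(H) on Cᴴ is of polyhedral type.*

*Proof.* By the Siegel property [Lo, Theorem 3.8], the set Σ = {γ : γΠ ∩ Π ∩ C ≠ ∅} is finite. A finite group H fixes some x ∈ C. If x ∈ γΠ, then γ⁻¹Hγ ⊂ Σ. Hence there are finitely many conjugacy classes of finite subgroups.

There are finitely many maps H → Σ. So, as x ranges over Cᴴ, the elements γ above lie in finitely many cosets C_Γ(H)γᵢ. The cones γᵢΠ ∩ (ℝⁿ)ᴴ generate the required polyhedral cone. The action of C_Γ(H) on Cᴴ has finite kernel, so C_Γ(H) is F∞ by [Lo, Corollaries 4.15 and 4.16]. ∎

**Lemma 2.3.** *Let K be a compact normal subgroup of a Lie group 𝒢, with K⁰ a torus, and let F be finite. Each fibre of Hom(F,𝒢) → Hom(F,𝒢/K) is a finite union of K⁰-conjugacy classes. If F ⊂ 𝒢, its centralizer maps onto a finite-index subgroup of the centralizer of its image in 𝒢/K.*

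*Proof.* There are finitely many lifts to 𝒢/K⁰. For each, the lifts to 𝒢 up to K⁰-conjugacy, if any exist, are parametrized by the finite group H¹(F,K⁰) ≅ H²(F,π₁K⁰). For the last assertion, the centralizer in 𝒢/K acts on the finite set of K-conjugacy classes of lifts. The stabilizer of the inclusion is the stated image. ∎

## 3. Two inequalities

In §§3–5, X is a strict Calabi–Yau threefold and V = Pic(X)⊗ℝ. A product xy is regarded as an element of V\*. Put

c = c₂(X) ∈ V\*, Z = {D ∈ Nef(X) : c·D = 0}.

The class c is nonnegative on nef classes [Mi]. We use the following standard facts.

**Hodge index.** For A ample, the form (x,y) ↦ Axy is nondegenerate with exactly one positive eigenvalue. In particular,

(H) if D is nef, D² ≠ 0, Dx = 0 and x ≠ 0, then Ax² < 0.

For D ≠ 0 nef, B_D(x,y) = Dxy has exactly one positive eigenvalue. It is nonnegative on Q_D × Q_D, where Q_D is the closed convex cone {x : Dx² ≥ 0, DAx ≥ 0}.

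**Cone theorem.** Since K_X = 0, a big class is negative on only finitely many extremal rays of the Mori cone. Each of these is spanned by a curve and has a birational contraction.

**Zariski decomposition** [Na, Chapter III], [E+]. A big class M decomposes as P(M) + N(M). Here N(M) is effective, and P(M) lies in the closed movable cone and has the same volume as M. Adding a nef class does not increase N(M). Adding a positive multiple of a component of N(M) does not change the volume.

For an irreducible curve C, let σ_C(M) be the infimum of mult_C Δ over effective ℝ-divisors Δ ≡ M. This function is continuous on the big cone, and it is positive if M·C < 0.

**Differentiability** [BFJ]. The volume is C¹ on the big cone, with derivative 3⟨M²⟩. For M rational, ⟨M²⟩ is the limit of m⁻² times the moving self-intersection of |mM|.

**Proposition 3.1.** *For every prime divisor E and nef class H,*

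E²H ≥ −(3/2) c·H.

*In particular, for 0 ≠ D ∈ Z, every effective class lies in Q_D, and every big class M satisfies DM² > 0.*

The proof adapts the elementary modification in Bogomolov's restriction theorem, with a change of polarization as in [La].

*Proof.* We may assume that H is ample and integral and that E²H < 0. Put t = −H²E/(HE²) > 0 and αᵤ = H(H+uE). Then αₜ·E = 0, and αₜ is nonnegative on every other prime divisor. Moreover H(H+uE)² > 0 for 0 ≤ u ≤ t.

For a torsion-free sheaf G of rank r, write Δ(G) = c₁(G)² − 2r·ch₂(G). We claim that

(∗) if G is αᵤ-semistable for some u ∈ [0,t], then Δ(G)·H ≥ 0.

We use induction on r. If G is α₀-semistable, this is Bogomolov's inequality.

Otherwise, the saturated subsheaves of larger α₀-slope have finitely many first Chern classes, by Grothendieck's lemma [HL, 1.7.9]. The slope of each equals that of G at a unique parameter in (0,u]. Let v be the largest such parameter, attained by G′. Slopes are affine in the parameter, so G is αᵥ-semistable. Hence so are G′ and G″ = G/G′.

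Let r′, r″ be their ranks and ξ = c₁(G′)/r′ − c₁(G″)/r″. Then αᵥ·ξ = 0, so Hξ² ≤ 0 by the Hodge index theorem. Now (∗) follows from

Δ(G)/r = Δ(G′)/r′ + Δ(G″)/r″ − (r′r″/r) ξ².

Apply this to F = ker(T_X → 𝒪_E(E)). Since K_X = 0, every torsion-free quotient of Ω¹_X has pseudoeffective determinant [CP, Theorem 1.2]. Thus every subsheaf of F has nonpositive αₜ-degree. As c₁(F) = −E has degree zero, F is αₜ-semistable.

The cokernel of T_X → 𝒪_E(E) is supported on Sing E. If Σ is its effective 1-cycle, then ch₂(F) = −c − E²/2 + Σ. Therefore

0 ≤ Δ(F)·H = (6c + 4E² − 6Σ)·H.

This proves the inequality. For D ∈ Z it places all prime divisors in Q_D, and hence all big classes in the interior of Q_D. ∎

Define the *volume defect* δ(M) = vol(M) − M³. It is continuous on V and vanishes on nef classes.

**Proposition 3.2.** *Let H be nef, and suppose Mₜ = M + tH is nef for t ≫ 0. Suppose that, for all t > s, the class Mₜ is big and MₜHE ≥ 0 for every prime divisor E. Then δ(Mₜ) is nonnegative and nonincreasing on [s,∞). For every irreducible curve C,*

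δ(Mₛ) ≥ 3 ∫ₛ^∞ [ Mₜ·H·N(Mₜ) + σ_C(P(Mₜ))² (H·C) ] dt.

*Proof.* Let P be a rational class in the interior of the movable cone. For divisible m, two general members of |mP| meet properly. Their intersection is the moving self-intersection plus an effective cycle in the base locus. The latter contains C with multiplicity at least m²σ_C(P)². Hence

P²H ≥ ⟨P²⟩·H + σ_C(P)² (H·C).

By continuity this holds for every big P in the closed movable cone.

Write Mₜ = P + N. The function x ↦ vol(Mₜ+x) − vol(P+x) is nonnegative and vanishes at 0, so ⟨Mₜ²⟩ = ⟨P²⟩. Also

Mₜ²H − P²H = MₜHN + PHN ≥ MₜHN,

since P is a limit of movable classes. Thus −dδ(Mₜ)/dt = 3(Mₜ²H − ⟨Mₜ²⟩·H) is at least three times the stated integrand. Integrate, using δ(Mₜ) = 0 for t ≫ 0. ∎

## 4. A criterion for lattice automorphisms to be geometric

**Proposition 4.1.** *Let D ∈ Z satisfy D² ≠ 0 and D³ = 0; it need not be rational. Let Λ ⊂ GL(Pic X) be a group preserving c and the cubic form. Assume that, for each λ ∈ Λ:*

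- *λD is nef;*
- *for each ample a, the class λ(a+sD) is nef for s sufficiently large, depending on λ and a.*

*Then a finite-index subgroup of Λ is induced by automorphisms of X.*

*Proof.* Fix a Euclidean norm, an ample class A, and r > 0 such that the closed ball B(A,2r) consists of ample classes. In Steps 1–3 we find a k, independent of λ, such that λ(A+kD) is nef.

**Step 1.** *There is a constant K such that λ(a+kD) is big and 0 ≤ δ(λ(a+kD)) ≤ K for all λ ∈ Λ, a ∈ B(A,2r) and k ≥ 0.*

Put H = λD ∈ Z, Mₜ = λ(a+tD) and τ = a²D/(2aD²). We have

Mₜ²H = 2(t+τ)aD² and MₜH² = aD² > 0.

So Mₜ ∈ Q_H for t ≥ −τ. By Proposition 3.1, MₜHE ≥ 0 for these t and all prime divisors E, and M₋τ is not big.

Hence t₀ = inf{t : Mₜ is big} satisfies t₀ ≥ −τ, and Proposition 3.2 applies with s = t₀. For t ≥ t₀ it gives

0 ≤ δ(Mₜ) ≤ δ(M_{t₀}) = −(a+t₀D)³.

Since (a+tD)³ > 0 for t ≥ 0, we get t₀ ∈ [−τ,0). The right-hand side is therefore bounded independently of λ and a.

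**Step 2.** *There is k₀ with the following property. If k ≥ k₀, the class λ(A+kD) is nef, and a ∈ B(A,r), then every component E of N(λ(a+kD)) satisfies (λD)E = 0 in V\*.*

Suppose there is a sequence of counterexamples (k,λ,a,E) with k → ∞. Put e = λ⁻¹E and u = e/|e|. Proposition 3.1 gives E ∈ Q_{λD} = λQ_D, so aDu, Du² and D²u are nonnegative.

Adding a positive multiple of E does not change the volume. Step 1 therefore gives

(a+ru+kD)³ ≤ vol(λ(a+ru+kD)) = vol(λ(a+kD)) ≤ (a+kD)³ + K.

Expanding,

6kr·aDu + 3kr²·Du² + 3k²r·D²u = O(1).

Thus aDu = O(1/k). By the Hodge index theorem, 0 ≤ Du² ≤ (aDu)²/(a²D) = O(1/k²).

Pass to a subsequence with a → a′ and u → u′. Then a′Du′ = 0 and Du′² = 0, so Du′ = 0. By (H),

(A+kD)u² → Au′² < 0.

On the other hand, Proposition 3.1 for the nef class λ(A+kD) gives

|e|² (A+kD)u² ≥ −(3/2) c·A.

So the integral vectors e are bounded, and hence constant along a subsequence. Then De = 0, a contradiction.

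**Step 3.** *The least k ≥ 0 for which λ(A+kD) is nef is bounded independently of λ.*

We may assume k > k₀ ≥ 0. Since λA is big, the cone theorem gives a contractible extremal ray on which λ(A+kD) vanishes and λD is positive.

A prime divisor E with (λD)E = 0 contains no curve of this ray. Indeed, λD|_E is then nef and has degree zero against an ample class, so it is numerically trivial.

If the contraction were divisorial, its exceptional divisor would be a component of N(λ(A−εD+kD)) for small ε > 0. This contradicts Step 2, so the contraction is small. A contracted curve C is then a smooth rational curve with normal bundle of type (−1,−1), (0,−2) or (1,−3) [Pi].

A prime divisor Y of multiplicity μ along C gives a nonzero section of Sym^μ(N\*_{C/X}) ⊗ 𝒪_C(Y). Hence Y·C + 3μ ≥ 0. Consequently

σ_C(P) ≥ −P·C/3 for every big P.

For a ∈ B(A,r) and t ≥ 0, put Mₜ = λ(a+(k+t)D). By Step 2, C is not contained in N(Mₜ) ≤ N(M₀). So P(Mₜ)·C ≤ Mₜ·C. Suppose M₀·C = −m < 0, and put h = λD·C > 0. Step 1 and Proposition 3.2 give

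K ≥ 3 ∫₀^{m/h} ((m−th)/3)² h dt = m³/9.

Since M₀·C = λ(a−A)·C, the linear form x ↦ λx·C has norm at most (9K)^{1/3}/r. It is integral, so it belongs to a finite set independent of λ. Therefore k = −(λA·C)/(λD·C) is bounded.

**Step 4.** Choose a simplex in the ample cone so large that every translate has an interior lattice point. Apply Step 3 to its vertices, with a common k. Let L be an interior lattice point of the translate by kD. Then λL is ample for every λ ∈ Λ, and (λL)³ = L³.

By Szendrői's theorem [Sz, Corollary 4.5], ample integral classes of bounded cube form finitely many Aut(X)-orbits. The stabilizer of L in Λ is finite, because it preserves the definite form B_L on the orthogonal complement of L. Hence Λ lies in finitely many cosets of the image of Aut(X). ∎

## 5. Proof of Theorem B

An anti-holomorphic automorphism acts on V by minus its action on cohomology, as in [CF]. Thus Γ preserves the cubic form, c, the nef cone, and the classes of prime divisors and of curves. If Γ is virtually solvable, (a) holds. **Assume that it is not.**

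Call g ∈ Γ *expanding* if its spectral radius θ exceeds 1. Then g⁻¹ is also expanding. By the Perron–Frobenius theorem for cones, g and g⁻¹ have nef eigenvectors D₊ and D₋ for their spectral radii. These are not proportional, and they lie in Z because c is invariant.

A subgroup of GLₙ(ℤ) without expanding elements is virtually unipotent, by the theorems of Kronecker and Kolchin. Passing to Zariski closures, we obtain:

(†) For every finite-index subgroup Γ₀ ⊂ Γ, the group [Γ₀,Γ₀] contains an expanding element.

### 5.1. Contractions

**Lemma 5.1.** *Let D lie in the relative interior of a Γ-invariant convex subcone of Z. Suppose that D² ≠ 0 and that D is the class of an effective ℝ-divisor. Then D is the pull-back of an ample class under a KAut(X)-equivariant contraction φ: X → S. Moreover dim S ≥ 2, c·φ\*N¹(S) = 0, and the action of Γ on Amp(S) is of polyhedral type.*

*Proof.* Log abundance for threefolds [KMM], [Sh] gives φ. The contracted curves are those on which the whole subcone vanishes, so φ is equivariant. The form c is nonnegative on φ\*Nef(S) and vanishes at an interior point. Hence it vanishes on φ\*N¹(S).

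We use the classification of such contractions by Oguiso and Sakurai ([OS, §3], restated in [Og2, Theorem 2.9]). It gives S = Y/G with G finite, and one of the following.

- dim S = 3, Y is an abelian threefold, and X is the unique crepant resolution of S.
- dim S = 2, and Y is an abelian surface or a K3 surface with Du Val singularities. In this case X is birational over S to (Y×F)/G, where F is an elliptic curve and G acts diagonally.

The action of Aut(Y) on Amp(Y) is of polyhedral type [PS], [To]. Let J be the centralizer of G in Aut(Y). By Lemmas 2.2 and 2.3, the action of J on Amp(Y)ᴳ = Amp(S) is also of polyhedral type.

It remains to lift a finite-index subgroup of J to Aut(X); we follow [OS, §4]. If dim S = 3, all of J lifts by uniqueness. If dim S = 2, each j ∈ J lifts birationally, via (j,id). So J acts on the set of relative minimal models of X/S up to S-isomorphism. This set is finite [Ka, Theorem 3.6], and the stabilizer of X lifts to Aut(X). ∎

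Suppose Z contains a big class. Then any relative interior point D of Z is big, and Lemma 5.1 applies. An expanding element cannot fix D, because D²D₊ > 0. So the kernel of the action on Amp(S) is virtually unipotent, and (b) holds.

**From now on, assume that Z contains no big class.**

### 5.2. The numerical fibre class

The cubic form vanishes on span Z. Let D lie in the relative interior of Z. Since Z contains two non-proportional nef classes, D² ≠ 0.

The space span Z is isotropic for B_D, which has only one positive eigenvalue. Hence Dx ∈ ℝD² for all x ∈ span Z. If D′ is another relative interior point, then DD′ ≠ 0 is proportional to both D² and D′². Put f = D². By polarization,

xy = q(x,y) f for x,y ∈ span Z.

By the Hodge index theorem, q is nondegenerate with exactly one positive eigenvalue. The form f is nonnegative on effective classes and positive on big classes. For w ∈ Z with q(w,w) > 0, the hyperplane ker f is the B_w-orthogonal of the isotropic vector w. So B_w is negative semidefinite on ker f.

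The group Γ multiplies f by a positive character. Let Γ₁ ⊃ [Γ,Γ] be its kernel. For expanding g ∈ Γ₁, the product D₊D₋ is a nonzero multiple of f. Therefore

gD₊ = θD₊, gD₋ = θ⁻¹D₋, D₊² = D₋² = 0.

Let W be the span of all these D₊ and D₋, for expanding g ∈ Γ₁. It is Γ-invariant, and dim W ≥ 2 by (†).

Call a prime divisor E *vertical* if f·E = 0. For such E and for D in the relative interior of Z, Proposition 3.1 gives DE² ≥ 0. So E is in the kernel of B_D restricted to ker f. By linearity in D,

(1) wE ∈ ℝf for all w ∈ W and all vertical E.

### 5.3. Infinitely many vertical divisors

Suppose there are infinitely many vertical prime divisors, and let V′ be their span. A relation among them in Pic X gives a pencil without fixed components, with class M ∈ V′. For A ample, AM² ≥ 0.

Let g ∈ Γ₁ be expanding. The rays of D₊ and D₋ are irrational, since a rational eigenvector of g has eigenvalue ±1. By the Hodge index theorem, D₊M and D₋M are therefore nonzero.

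Using (1), write D₋x = ℓ(x)f for x ∈ V′. Then ℓ(M) ≠ 0 and ℓ∘g = θℓ. It follows that gM is not proportional to M, and that g has a θ-eigenvector x ∈ V′.

The spectral radius of g on V\* is θ < θ². Hence x² = xD₊ = 0, so x is proportional to D₊. The same argument applies to g⁻¹. We conclude that W ⊂ V′.

The pencils of classes M and gM define a dominant rational map X ⇢ ℙ¹×ℙ¹. Otherwise both would factor through a curve, which is rational because H¹(X,𝒪_X) = 0, and their classes would be proportional.

By Stein factorization and flattening, we obtain a birational morphism π: X′ → X with X′ normal, and an equidimensional contraction ψ: X′ → S′. Here S′ is a smooth surface, generically finite over ℙ¹×ℙ¹. If E is vertical, no component of π\*E dominates S′. Otherwise E + m(M+gM) would be big for large m, although f vanishes on it.

Take D in the relative interior of Z ∩ W, so that D² ≠ 0. Since D ∈ V′, the class π\*D is represented by an ℝ-Cartier divisor Θ with no component dominating S′. Let B be the largest ℝ-divisor on S′ with Θ − ψ\*B ≥ 0. This difference is ψ-nef and omits a component over each curve of S′. By Zariski's lemma, applied over a general very ample curve, it is zero.

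Thus B is nef, and B² > 0 because D² ≠ 0. So B is big, and D is the class of an effective ℝ-divisor.

Now apply Lemma 5.1. An element acting trivially on N¹(S) fixes D and f. It cannot be expanding, because DD₊ would be a nonzero multiple of f with eigenvalue θ. So (b) holds.

### 5.4. Finitely many vertical divisors

In this remaining case we prove (a). Let W⁺ be the component of {w ∈ W : q(w,w) > 0} that meets Z.

**Step 1: W⁺ ⊂ Z.**

A power of each expanding g ∈ Γ₁ fixes the classes of all vertical prime divisors E. Comparing eigenvalues in (1) gives D₊E = D₋E = 0. So wE = 0 for all w ∈ W and vertical E.

Let A be ample and E a non-vertical prime divisor. The Hodge index theorem on a resolution of E gives

(wAE)² ≥ (w²E)(A²E) > 0 for w ∈ W⁺.

As W⁺ is connected and meets Nef(X), we get wAE > 0. In particular wA² > 0.

Fix w ∈ W⁺ and put Mₜ = w + tA. For t > 0 we have Mₜ³ > 0, and MₜAE > 0 for every prime divisor E. Let t₀ = inf{t ≥ 0 : Mₜ is big}. If t₀ > 0, then δ(M_{t₀}) = −M_{t₀}³ < 0, contradicting Proposition 3.2. Hence t₀ = 0.

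Now δ(w) = 0, because w³ = 0 and f·w = 0. By Proposition 3.2, for each curve C and almost every t > 0, we have N(Mₜ) = 0 and σ_C(Mₜ) = 0. So w·C ≥ 0. Thus w is nef, and it lies in Z.

**Step 2: a rational subspace.**

Let Ξ be the face of the closed Mori cone on which W vanishes. By Step 1, it is cut out by any single D ∈ W⁺. It contains c and f. We claim:

(2) If D ∈ W⁺, f·x > 0, and x·C ≥ 0 for every curve C with class in Ξ, then x + sD is nef and big for s ≫ 0.

Write x = A₁ − A₂ with A₁, A₂ ample. Siu's inequality gives

vol(x+sD) ≥ (A₁+sD)³ − 3(A₁+sD)²A₂ = 3s²D²x + O(s).

So x + s₀D is big for some s₀. It is negative on finitely many extremal rays, each spanned by a curve. By hypothesis D is positive on these rays. This proves (2).

Let W′ be the common kernel of c and of all curves with class in Ξ. It is a rational Γ-invariant subspace containing W.

The form f vanishes on W′, since otherwise (2) would produce a big class in Z. For x ∈ W′ and every real t, (2) now shows that A + tx is nonnegative on Ξ. Hence **W′ is the annihilator of Ξ**.

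Put V̄ = V/W′. The dual cone 𝒞 ⊂ V̄ of Ξ is closed and Γ-invariant. It has nonempty interior and contains no line.

**Step 3: the image of Γ in GL(V̄) is virtually solvable.**

The eigenvalue estimates here are in the spirit of [LB].

Let R be the kernel of B_w restricted to ker f, for w ∈ W⁺. It is independent of w, because mw − w′ ∈ W⁺ for any w′ ∈ W⁺ and large m. Thus R is Γ-invariant, and wR ⊂ ℝf for all w ∈ W. Let R̄ be its image in V̄, and put

U = (ker f)/(R+W′).

The representation V̄ has a filtration with successive quotients R̄, U and V/ker f.

Fix an expanding g ∈ Γ₁. Let s ≥ 1 be the larger of the spectral radii of g and g⁻¹ on V̄. We examine the three quotients.

- On V/ker f, the element g acts trivially.

- On (ker f)/R, the forms −D₊x² and −D₋x² are semipositive, and their sum is definite. The element g multiplies them by θ⁻¹ and θ. So this space embeds equivariantly into a sum of two spaces on which g is a similitude, with ratios θ^{−1/2} and θ^{1/2}. Hence g is semisimple on U, with eigenvalues of modulus θ^{±1/2}.

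- Put R₀ = {x : D₊x = D₋x = 0}. Then R = R₀ + ℝD₊ + ℝD₋, so R₀ surjects onto R̄. For x ∈ R₀, (H) shows that −x² ∈ Ξ, and that ‖x‖² = −Ax² defines a norm. For n ∈ ℤ,

  ‖gⁿx‖² = −(g⁻ⁿA)x² ≤ const · ‖g⁻ⁿ‖_{V̄} · ‖x‖².

  So g and g⁻¹ have spectral radius at most √s on R̄.

We claim that U = 0. Suppose not. Then s = θ^{1/2}, and the eigenvalues of modulus s^{±1} on V̄ come exactly from U.

Let p₊ and p₋ be the corresponding spectral projectors on V̄. They are limits of subsequences of s⁻ⁿgⁿ and s⁻ⁿg⁻ⁿ, so they preserve 𝒞. They kill R̄, take values in (ker f)/W′, and induce complementary projectors on U.

Let 𝒦 be the image of 𝒞 ∩ ((ker f)/W′) in U. It is Γ-invariant and independent of g. It is nonzero because 𝒞 spans V̄. It is also the preimage of 𝒞 under the linear section U → V̄ induced by p₊ + p₋. So 𝒦 is closed, contains no line, and

𝒦 = p₊𝒦 ⊕ p₋𝒦.

A closed convex cone containing no line is uniquely a finite direct sum of indecomposable cones. Hence a finite-index subgroup Γ₀ ⊂ Γ preserves a nonzero indecomposable summand 𝒦′.

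By (†), we may take g ∈ [Γ₀,Γ₀] above. Then g has determinant 1 on span 𝒦′. But 𝒦′ lies in p₊𝒦 or p₋𝒦, so the eigenvalues of g on its span all have modulus θ^{1/2}, or all have modulus θ^{−1/2}. This contradiction proves U = 0.

It follows that s ≤ √s, so s = 1. Thus every element of Γ₁ has spectral radius 1 on V̄. Since V̄ carries an invariant lattice, the image of Γ₁ is virtually unipotent. As Γ/Γ₁ is abelian, the image of Γ is virtually solvable, and hence virtually polycyclic.

**Step 4: the kernel Γ₂ of Γ → GL(V̄) is arithmetic.**

Let Λ ⊂ GL(Pic X) consist of the elements that preserve the cubic form and W and act trivially on V̄. These conditions are Zariski closed, so Λ is arithmetic. It contains Γ₂.

The group Λ preserves c and f, since they factor through V̄. It therefore preserves q on W. A subgroup Λ⁺ of index at most two preserves W⁺.

Fix D ∈ W⁺. For λ ∈ Λ⁺, the class λD is nef by Step 1. For a ample, λa lies in a + W′, so λa + sλD is nef for s ≫ 0 by (2). Proposition 4.1 shows that Γ₂ = Γ ∩ Λ has finite index in Λ.

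This proves (a) and completes the proof of Theorem B. ∎

## 6. Proof of Theorem A

**The factors.** We first check that π₀KAut(Y) is tame for each factor Y. If Y is projective and simply connected with c₁ = 0, then KAut(Y) acts on Pic Y with finite kernel.

- For a strict Calabi–Yau threefold, use Theorem B and Lemmas 2.1 and 2.2. In case (a), the preimage of a finite subgroup of the quotient is arithmetic, so Lemma 2.1(2) applies.
- For a projective hyperkähler manifold, the action on the ample cone is of polyhedral type, by the theorem of Amerik and Verbitsky; see [CF, Theorem 6.6]. Apply Lemma 2.2.
- For a non-projective hyperkähler manifold, KAut(Y) is virtually polycyclic, by [Og1] or [CF, §8].
- The additional strict factors allowed in the theorem are covered by the previous two arguments.
- For a torus with complex structure I, the component group is {γ ∈ GL(H₁(Y,ℤ)) : γI = ±Iγ}, which is arithmetic.

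**Products.** Let X̃ = T × ∏Yᵢ be a Beauville–Bogomolov cover. Since π₁(X) is finitely generated, we may choose it to correspond to a characteristic subgroup of finite index. Let G be its Galois group.

By uniqueness of the decomposition [Be], every Klein automorphism of X̃ is a product of maps between factors. These maps are all holomorphic or all anti-holomorphic. Group together the Yᵢ that are holomorphically or anti-holomorphically isomorphic. Then π₀KAut(X̃) has finite index in a group of the form

π₀KAut(T) × ∏ⱼ (KAut(Yⱼ) ≀ S_{mⱼ}).

It is tame by Lemma 2.1. The identity component of KAut(X̃) is T.

**Descent.** Every Klein automorphism of X lifts to X̃. So KAut(X) = N/G, where N is the normalizer of G in KAut(X̃).

The map π₀N → π₀KAut(X̃) has finite kernel, because N ∩ T is compact. By Lemma 2.3, its image has finite index in the normalizer of the image of G. By Lemma 2.1, the groups π₀N, π₀KAut(X) and π₀Aut(X) are tame. This is (3).

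For finite F, the set Hom(F, π₀KAut(X)) is therefore finite up to conjugacy. Since Aut⁰(X) is a compact torus, Lemma 2.3 gives (2).

Finally, take F = ℤ/2. If two real structures σ and σ′ satisfy σ = hσ′h⁻¹ with h anti-holomorphic, then σh is holomorphic and also conjugates σ′ to σ. This gives (1). ∎
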